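\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{times,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{{\mathbb{R}^n}}
\newcommand{\loc}{{\mathrm{loc}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\renewcommand{\div}{\operatorname{div}}

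\title{The Euler--Lagrange equation characterizes scalar minimizers of convex energies with arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the scalar local minimizers of a convex energy are exactly the renormalized solutions of its Euler--Lagrange equation, and that the equation holds in the sense of distributions as soon as the stress is locally integrable. No growth, coercivity, symmetry or differentiability is required of the integrand, and the minimizer only needs to have finite energy. The proof rests on a majorization theorem, according to which the capacity of every convex integrand is doubling and symmetric.
\end{abstract}

\maketitle

\section{Introduction and statement of the main result}

Let $\Omega\subset\Rn$ be open and $f\in L^1_\loc(\Omega)$. Suppose that the Carath\'eodory function $F:\Omega\times\Rn\to[0,\infty)$ is convex in the second variable and that $F(x,0)=0$. We say that $u\in W^{1,1}_\loc(\Omega)$ has \emph{finite energy} if $F(\cdot,\nabla u)\in L^1_\loc(\Omega)$, and we write $\cV$ for the space of bounded functions in $W^{1,1}(\Omega)$ with compact support. A function $u$ of finite energy is a \emph{local minimizer} if
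\begin{equation}\tag{$\min F$}\label{eq:min}
\int_\Omega F(x,\nabla u+\nabla\phi)-F(x,\nabla u)+f\phi\,dx\ge0
\end{equation}
for all $\phi\in\cV$. Our only structural assumption is that
\begin{equation}\label{eq:comp}
\Phi(\xi)-h(x)\le F(x,\xi)\le\Phi(\beta\xi)+h(x)
\end{equation}
for some convex $\Phi:\Rn\to[0,\infty)$ with $\Phi(0)=0$, some $\beta\ge1$ and some $h\in L^1_\loc(\Omega)$. This restricts only the dependence on $x$. Every autonomous convex integrand $F:\Rn\to\R$ is covered once an affine function has been subtracted.

It is a long-standing question in what sense such minimizers solve the Euler--Lagrange equation $\div\sigma=f$. Here $\sigma$ should be a \emph{stress} of $u$, that is, a measurable selection of the subdifferential $\partial F(\cdot,\nabla u)$; for differentiable $F$ this means that $\sigma=F'(\cdot,\nabla u)$. The equation was conjectured to hold with an integrable stress, see Cellina and Mazzola \cite{CelM09} and the survey \cite{Cel17}. The difficulty is that $u+\epsilon\eta$ may have infinite energy for a smooth $\eta$ and every $\epsilon\ne0$. So even when the first variation is a convergent integral, it cannot be obtained by differentiating the energy.

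Earlier work avoids this difficulty in one of two ways. The first is to restrict the growth of $F$. Bonfanti and Cellina \cite{BonC10} treated locally bounded minimizers of non-differentiable energies under growth estimates, Bonfanti, Cellina and Mazzola \cite{BonCM12} a class of superexponential energies, and Caielli and Cellina \cite{CaiC13} energies whose growth forces the minimizer to be locally bounded; see also \cite{Cel14}. The second way is to assume more than finite energy of the boundary values, as was done by Degiovanni and Marzocchi \cite{DegM09}. Carozza, Kristensen and Passarelli di Napoli \cite{CarKP15}, Koch and Kristensen \cite{KocK_pp} and, for non-autonomous energies, Harjulehto, H\"ast\"o and Torricelli \cite{HarHT_pp} all require that
\begin{equation}\label{eq:room}
F(\cdot,t\nabla w_0)\in L^1(\Omega)\quad\text{for some $t>1$ and some competitor $w_0$.}
\end{equation}
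The same hypothesis, with $w_0=u$, appears in the recent regularity paper \cite{MasNP_pp}.

We make neither kind of assumption. The minimizer may then be unbounded and its stress may fail to be locally integrable, so the equation needs an interpretation. In the usual notion of renormalized solution \cite{BocGDM93} the test functions are cut off where $|u|$ is large. Example~\ref{eg} shows that this is not enough, and we allow one more function in the cut-off.

\begin{definition}\label{def}
A \emph{gauge} is a non-negative $\psi\in W^{1,1}_\loc(\Omega)$ with $F(\cdot,\mu\nabla\psi)\in L^1_\loc(\Omega)$ for every $\mu\in\R$. A function $u$ of finite energy is a \emph{renormalized solution} if there are a stress $\sigma$ and a gauge $\psi$ such that $\chi_{\{|u|+\psi\le k\}}\,\sigma\cdot\nabla u\in L^1_\loc(\Omega)$ for every $k>0$ and
\begin{equation}\label{eq:EL}
\int_\Omega\sigma\cdot\nabla\phi+f\phi\,dx=0
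\end{equation}
whenever $\phi=\eta\,\theta(u,\psi)$ with $\eta\in C^\infty_0(\Omega)$ and $\theta\in C^1_0(\R^2)$.
\end{definition}

The integral converges absolutely for such $\phi$, since every stress satisfies
\begin{equation}\label{eq:stress}
\sigma\cdot\nabla u\ge0\quad\text{and}\quad\sigma\cdot\xi\le\sigma\cdot\nabla u+F(x,\xi)\quad\text{for all }\xi\in\Rn.
\end{equation}
In our main result we say that an integral \emph{exists} if the positive or the negative part of the integrand is integrable.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:comp}. A function $u$ is a local minimizer if and only if it is a renormalized solution. In this case the stress from Definition~\ref{def} satisfies \eqref{eq:EL} also for every Lipschitz function $\phi\in\cV$ for which the integral exists. In particular,
\[
\div\sigma=f
\]
in the sense of distributions in every open set where $\sigma$ is locally integrable.
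\end{theorem}

Thus, for a differentiable integrand, the classical weak equation holds whenever it makes sense. We also obtain the corresponding inequality for supersolutions, which covers the obstacle problem, and the fact that minimality can be checked in arbitrarily small balls.

\begin{corollary}\label{cor}
Assume \eqref{eq:comp}, let $F(x,\cdot)$ be differentiable and let $u$ have finite energy.
\begin{enumerate}
\item If \eqref{eq:min} holds for all non-negative $\phi\in\cV$, then $\int_\Omega F'(x,\nabla u)\cdot\nabla\eta+f\eta\,dx\ge0$ for every non-negative Lipschitz function $\eta\in\cV$ for which the integral exists.
\item If $u$ is a local minimizer in some neighborhood of each point of $\Omega$, then it is a local minimizer in $\Omega$.
\end{enumerate}
\end{corollary}

Our substitute for \eqref{eq:room} is Theorem~\ref{thm:majorant}. It says that a function $w$ with compact support and $0\le w\le1$ has, for every $\lambda\ge2$, a majorant $\psi\ge\lambda w$ with
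\begin{equation}\label{eq:doubling}
\int_\Rn\psi+\max\{\Phi(\nabla\psi),\Phi(-\nabla\psi)\}\,dx\le\lambda^{c(n)}\int_{\{w>0\}}1+\Phi(\nabla w)\,dx.
\end{equation}
In other words, the capacity associated with $\Phi$ is doubling and symmetric with dimensional constants, even though $\Phi$ need be neither. We use such majorants to cut off the set where $u$ is large. The argument depends on maxima and minima of functions, and we make no claims about vector-valued minimizers.

\begin{example}\label{eg}
\leavevmode
\begin{enumerate}
\item Condition \eqref{eq:comp} holds for $F(x,\xi)=\Psi(\omega(x)\xi)$, where $\Psi\ge0$ is any convex function with $\Psi(0)=0$ and $\omega$ is measurable with values in a compact subset of $(0,\infty)$. This includes the energy $e^{\omega(x)|\xi|}-1$ from \cite{HarHT_pp}. The condition generally fails for double phase and variable exponent energies, but for doubling energies \eqref{eq:room} is automatic.
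\item The gauge cannot be omitted. Let $F(\xi)=e^{\xi_1^2}-1$, $f=0$ and $\Omega=\{|x_1|<1,\ r<\frac1{10}\}\subset\R^3$, where $r=|(x_2,x_3)|$. Define $a=a(r)>0$ by $e^{a^2}=r^{-2}|\log r|^{-3/2}$. Then $u=x_1a$ has finite energy, and it is a local minimizer by Jensen's inequality on lines. Since $ae^{a^2}\approx r^{-2}|\log r|^{-1}$, neither $\sigma=(2ae^{a^2},0,0)$ nor $\chi_{\{|u|\le1\}}\sigma\cdot\nabla u$ is integrable near the origin. Here $\psi=a$ is a suitable gauge.
\end{enumerate}
\end{example}

We write $B_R:=\{x\in\Rn:|x|<R\}$ and $s_+:=\max\{s,0\}$. The letter $c$ stands for exponents that depend only on $n$ and may change from line to line. Since always $\lambda\ge2$, dimensional constants can be absorbed into $\lambda^c$.

\section{Majorizing functions of finite energy}\label{sect:majorants}

In this section $\Phi:\Rn\to[0,\infty)$ is convex, $\Phi(0)=0$ and $\Phi(\xi)\to\infty$ as $|\xi|\to\infty$. The last property can be arranged in \eqref{eq:doubling} and in Lemmas~\ref{lem:gauge} and~\ref{lem:local} by adding a small multiple of $|\xi|$ to $\Phi$, so these statements hold without it. For $t>0$ we put
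\[
G(\xi):=\max\{\Phi(\xi),\Phi(-\xi)\},\qquad K_t:=\{\Phi\le t\},\qquad S_t:=\{G\le t\}=K_t\cap(-K_t).
\]
Let $S_\infty:=\Rn$ and let $\|\cdot\|_t$ be the norm with unit ball $S_t$. The polar of a convex body $K$ is $K^\circ:=\{y:y\cdot\xi\le1\text{ for all }\xi\in K\}$. Since $\Phi(s\xi)\le s\Phi(\xi)$ for $s\in[0,1]$,
\begin{equation}\label{eq:basic}
t\|\xi\|_t\le T\|\xi\|_T\ \text{ for }t\le T\qquad\text{and}\qquad y\cdot\xi\le1+\tfrac1t\Phi(\xi)\ \text{ for }y\in K_t^\circ.
\end{equation}
For the same reason the convex function $G_t:=\max\{G,t\|\cdot\|_t\}$ equals $t\|\cdot\|_t$ in $S_t$. The first level at which the sets $S_t$ have doubled in every direction is
\[
t^+:=\max_{\xi\in S_t}G(2\xi);\qquad\text{thus }2S_t\subset S_{t^+}\text{ and }t^+\ge2t.
\]

By John's theorem \cite{Joh48}, a convex body contains an ellipsoid whose concentric dilate by the factor $n$ contains the body; for a symmetric body the center is the origin. It follows that there is $\gamma=\gamma(n)\in(0,1]$ such that, for convex bodies $P\subset P'$ with $|P'|\le2|P|$,
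\begin{equation}\label{eq:John}
\ell+\gamma(P'-P')\subset P\quad\text{for some }\ell\in P.
\end{equation}
Indeed, after an affine map $\overline{B_1}\subset P\subset\overline{B_n}$. Then $P'$ contains the convex hull of $B_1$ and any one of its points, so the bound on its volume bounds its diameter.

Let $\cW$ consist of all $w\in W^{1,1}(\Rn)$ with compact support, $0\le w\le1$ and $\Phi(\nabla w)\in L^1(\Rn)$. Let $\cL_T$ consist of all non-negative $\psi\in W^{1,1}(\Rn)$ with $\nabla\psi\in S_T$ a.e.; for $T<\infty$ these functions are Lipschitz. We measure the given function and its majorant by
\[
E_t(w):=\int_{\{w>0\}}t+\Phi(\nabla w)\,dx\quad\text{and}\quad I_t(\psi):=\int_\Rn t\psi+G_t(\nabla\psi)\,dx.
\]
The functional $I_t$ is convex. For $T<\infty$ it is lower semicontinuous on $\cL_T$ under locally uniform convergence, and $I_t(\sup_i\psi_i)\le\sum_iI_t(\psi_i)$ for $\psi_i\in\cL_T$.

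The following theorem is the core of the paper. Its case $J=0$, $T_0=1$ is \eqref{eq:doubling}. The additional levels are needed for the induction and for localization.

\begin{theorem}\label{thm:majorant}
Let $J\ge0$, $0<T_0<\dots<T_J<T_{J+1}=\infty$, $\lambda\ge J+2$ and $w\in\cW$. Then there exist $\phi_j\in\cL_{T_{j+1}}$, $j=0,\dots,J$, such that
\begin{enumerate}
\item[(a)] $\sum_j\phi_j\ge\lambda w$ a.e.\ and $\sum_jI_{T_j}(\phi_j)\le\lambda^cE_{T_0}(w)$;
\item[(b)] $G(\mu\nabla\phi_j)\in L^1(\Rn)$ for all $j$ and all $\mu\in\R$;
\item[(c)] $T_1|\{\phi_0<\lambda w\}|\le\frac1\lambda E_{T_0}(w)$, provided that $J\ge1$.
\end{enumerate}
\end{theorem}

We argue by induction on $n$. If $\R^0$ is understood as a point of measure one, then the case $n=0$ holds with $\phi_0=\lambda w$ and $\phi_j=0$ for $j\ge1$. In the next two lemmas we assume the theorem in dimension $n-1$. The induction is possible because between the levels $t$ and $t^+$ there is a direction in which the sublevel sets hardly grow, and we can slice along it.

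\begin{lemma}\label{lem:weak}
Let $t<T\le t^+$, $\lambda\ge2$ and $w\in\cW$. Then there exists $\psi\in\cL_T$ with
\[
I_t(\psi)\le\lambda^cE_t(w)\quad\text{and}\quad T|\{\psi<\lambda w\}|\le\tfrac1\lambda E_t(w).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: slicing.} We show that for $z\in\cW$ and $\Lambda\ge2$ there is $\psi\in\cL_T$ with
\begin{equation}\label{eq:step1}
I_t(\psi)\le\Lambda^cE_t(z)\quad\text{and}\quad T|\{z\ge\tfrac18,\ \psi<\Lambda\}|\le\tfrac1\Lambda E_t(z).
\end{equation}
Since $T\le t^+$, some $\xi_0\in S_t$ satisfies $\Phi(2\xi_0)\ge T$. Then $2\xi_0$ is not an interior point of $K_T$, so there is $v\in\Rn$ with $\xi_0\cdot v=1$ and $\frac12v\in K_T^\circ$. The claim is invariant under linear changes of variables. We take $v$ as the first basis vector and choose the others in $\xi_0^\perp$. In the new coordinates $x=(x_1,x')$ we have $v=\xi_0=e_1$, so by \eqref{eq:basic}
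\begin{equation}\label{eq:wall}
G(e_1)\le t\quad\text{and}\quad\xi_1\le2+\tfrac2T\Phi(\xi)\quad\text{for all }\xi\in\Rn.
\end{equation}
A hat marks the objects associated with $\hat\Phi(\xi'):=\Phi(0,\xi')$ on $\R^{n-1}$. Note that $\hat G_t(\xi')=G_t(0,\xi')$.

Let $\delta:=1/(129\Lambda)$. For $i\in\mathbb Z$ we put $Q_i:=[i\delta,(i+1)\delta)$ and
\[
a_i(x'):=\fint_{Q_i}z\,dx_1,\qquad b_i(x'):=\fint_{Q_i}\Phi(\nabla z)\,dx_1,\qquad z_i:=\tfrac\delta2\big(a_i-\tfrac1{32}\big)_+.
\]
The average $m$ of $\partial_1z$ over $Q_i$ satisfies $|m|\le1/\delta$ because $0\le z\le1$, and $\Phi(m,\nabla a_i)\le b_i$ by Jensen's inequality. The vector $\frac\delta2(0,\nabla a_i)$ is the midpoint of $\delta(m,\nabla a_i)$ and $-\delta me_1$. Hence $\hat\Phi(\nabla z_i)\le b_i+t$. Since $|\{z_i>0\}|\le32\int a_i\,dx'$, we get
\[
\delta\sum_i\hat E_t(z_i)\le\delta\sum_i\int_{\R^{n-1}}64ta_i+b_i\,dx'\le64E_t(z).
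\]
We apply Theorem~\ref{thm:majorant} in dimension $n-1$, with the levels $t$ and $T$ and the parameter $\Lambda':=64\Lambda/\delta$. It gives $\phi_i\in\hat\cL_T$ with $\hat I_t(\phi_i)\le(\Lambda')^c\hat E_t(z_i)$ and $T|\{\phi_i<\Lambda'z_i\}|\le\hat E_t(z_i)/\Lambda'$. Define
\[
\psi_i(x):=\min\big\{\phi_i(x'),\,(\Lambda-\operatorname{dist}(x_1,Q_{i+1}))_+\big\}\quad\text{and}\quad\psi:=\sup_i\psi_i.
\]
Almost everywhere $\nabla\psi_i$ equals $(0,\nabla\phi_i)$, $\pm e_1$ or $0$. For fixed $x'$ the values $\pm e_1$ occur on a set of length at most $2\phi_i(x')$. Thus $\psi_i\in\cL_T$ and $I_t(\psi_i)\le(2\Lambda+3)\hat I_t(\phi_i)$, and the first inequality in \eqref{eq:step1} follows.

Suppose that $x_1\in Q_{i+1}$, $z(x)\ge\frac18$ and $b_i(x')+b_{i+1}(x')\le T/(64\delta)$. For almost all such $x$, \eqref{eq:wall} yields
\[
z(x)-a_i(x')\le\int_{Q_i\cup Q_{i+1}}(\partial_1z)_+\,dx_1\le4\delta+\tfrac{2\delta}T(b_i+b_{i+1})\le\tfrac1{16}.
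\]
Then $z_i(x')\ge\delta/64$, and so $\psi(x)\ge\Lambda$ unless $\phi_i(x')<\Lambda'z_i(x')$. By Chebyshev's inequality,
\[
T|\{z\ge\tfrac18,\ \psi<\Lambda\}|\le\delta\sum_i\Big(64\delta\int_{\R^{n-1}}b_i+b_{i+1}\,dx'+\frac{\hat E_t(z_i)}{\Lambda'}\Big)\le129\,\delta E_t(z),
\]
which completes the proof of \eqref{eq:step1}.

\emph{Step 2: removing the plateau.} Let $w\in\cW$ and $e:=\int_{\{0<w<1\}}t+\Phi(\nabla w)\,dx$. We construct $\psi\in\cL_T$ with
\begin{equation}\label{eq:step2}
\int G_t(\nabla\psi)\,dx\le\lambda^ce,\quad t\int\psi\,dx\le\lambda^c\Big(e+t\int w\,dx\Big),\quad T|\{w=1,\ \psi<\lambda\}|\le\frac e\lambda.
\end{equation}
Since $\int\nabla w\,dx=0$, it follows from \eqref{eq:basic} that
\begin{equation}\label{eq:sym}
\int|y\cdot\nabla w|\,dx=2\int(y\cdot\nabla w)_+\,dx\le\frac{2e}t
\end{equation}
for $y\in K_t^\circ$. By convexity the same holds for $y$ in $B:=S_t^\circ$, which is the convex hull of $K_t^\circ\cup(-K_t^\circ)$. If $y_1,\dots,y_n\in B$ maximize the determinant, then every point of $B$ has coordinates in $[-1,1]$ in this basis. Hence $\|\xi\|_t\le\sum_i|y_i\cdot\xi|$ and $\int\|\nabla w\|_t\,dx\le2ne/t$.

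Let $\rho:=2n\lambda$ and $g(x):=\fint_{\rho B}w(x+y)\,dy$. For $y\in B$ and $s>0$ we have $\rho B+sy\subset(\rho+s)B$, and so $g(x+sy)-g(x)\le(1+s/\rho)^n-1$. Thus $2\lambda\nabla g\in S_t$ a.e., and
\[
\int G_t(2\lambda\nabla g)\,dx=2\lambda t\int\|\nabla g\|_t\,dx\le4n\lambda e.
\]
Moreover, $\int g\,dx=\int w\,dx$, and $\int|w-g|\,dx\le2\rho e/t$ by \eqref{eq:sym}. The function $z:=\frac12(w-g-\frac14)_+$ therefore satisfies $t|\{z>0\}|\le16n\lambda e$ and $\Phi(\nabla z)\le\frac12\Phi(\nabla w)+\frac t2$. So $E_t(z)\le25n\lambda e$. Where $w=1$, we have either $2\lambda g\ge\lambda$ or $z\ge\frac18$. Consequently \eqref{eq:step2} holds for the maximum of $2\lambda g$ and the function from Step~1 with $\Lambda:=25n\lambda^2$.

\emph{Step 3: all heights.} We use Maz'ya's dyadic truncations \cite{Maz11}. For $r=\frac12,\frac14,\dots$ let $w_r:=\min\{(w-r)_+,r\}$ and $e_r:=\int_{\{r<w<2r\}}t+\Phi(\nabla w)\,dx$. We apply Step~2 to $x\mapsto w_r(rx)/r$ with the parameter $4\lambda$ and scale back. This gives $\psi_r\in\cL_T$ with
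\[
I_t(\psi_r)\le\lambda^c\Big(e_r+t\int w_r\,dx\Big)\quad\text{and}\quad T|\{w\ge2r,\ \psi_r<4\lambda r\}|\le\frac{e_r}\lambda.
\]
We have $\sum_re_r\le E_t(w)$ and $\sum_rw_r=w$, and every positive value of $w$ lies in some interval $[2r,4r)$. Hence $\psi:=\sup_r\psi_r$ has the required properties.
\end{proof}

We want to apply this lemma at infinitely many levels, so we must not use the same energy repeatedly. The next lemma only uses the energy in the set where $w$ has been majorized. Its proof borrows the first-order condition for log-optimal portfolios \cite{BelC80}.

\begin{lemma}\label{lem:strong}
Let $t<T\le t^+$, $\lambda\ge2$ and $w\in\cW$. Then there exists $\psi\in\cL_T$ with
\[
I_t(\psi)\le\lambda^cs\quad\text{and}\quad T|\{\psi<\lambda w\}|\le\frac s\lambda,\quad\text{where}\quad s:=t|\{w>0\}|+\int_{\{\psi\ge\lambda w\}}\Phi(\nabla w)\,dx.
\]
\end{lemma}

\begin{proof}
Let $U:=\{w>0\}$ and $\kappa:=(6\lambda)^{-c-1}$, with $c$ from Lemma~\ref{lem:weak}. Let $\psi$ maximize
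\[
T\int_U\log\min\Big\{1,\frac\psi{\lambda w}\Big\}\,dx-\kappa I_t(\psi)
\]
over $\cL_T$. The functional is finite for a sufficiently large and flat cone, and a maximizer exists by the Arzel\`a--Ascoli theorem and Fatou's lemma. It is positive a.e.\ in $U$. Put $A:=\{\psi<\lambda w\}$ and $m:=\min\{\lambda w,\psi\}$. Then $E_t(m/\lambda)\le s+T|A|$. Lemma~\ref{lem:weak}, applied to $m/\lambda$ with the parameter $6\lambda$, gives $\psi'\in\cL_T$ such that
\[
\max\{\kappa I_t(\psi'),\,T|A'|\}\le\frac{s+T|A|}{6\lambda},\quad\text{where }A':=\{\psi'<6m\}.
\]
For $\alpha\in(0,\frac12)$ let $m_\alpha:=\min\{\lambda w,(1-\alpha)\psi+\alpha\psi'\}$. By the maximality of $\psi$ and the convexity of $I_t$,
\[
T\int_U\frac1\alpha\log\frac{m_\alpha}m\,dx\le\kappa I_t(\psi')-\kappa I_t(\psi).
\]
The integrand is at least $\frac1\alpha\log(1-\alpha)$ everywhere and vanishes in $U\setminus(A\cup A')$. In $A\setminus A'$ its limit as $\alpha\to0$ is at least $1$. Fatou's lemma gives
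\[
T|A|+\kappa I_t(\psi)\le2T|A'|+\kappa I_t(\psi')\le\frac{s+T|A|}{2\lambda},
\]
and the claim follows when we absorb the last term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:majorant}]
Let $t_0<t_1<\cdots$ enumerate the numbers $T_0,T_0^+,(T_0^+)^+,\dots$ together with $T_1,\dots,T_J$. Then $t_k\to\infty$ and $t_{k+1}\le t_k^+$. Summing a geometric series and at most $J$ further terms, we find that
\begin{equation}\label{eq:geom}
S_{t_0}+\dots+S_{t_k}\subset(J+2)S_{t_k}\subset\lambda S_{t_k}.
\end{equation}
We claim that every convergent series with terms $\xi_k\in S_{t_{k+1}}$ satisfies
\begin{equation}\label{eq:resum}
G_{t_m}\Big(\frac1{2\lambda}\sum_{k\ge m}\xi_k\Big)\le\sum_{k\ge m}G_{t_k}(\xi_k)=:\tau.
\end{equation}
We may assume that $0<\tau<\infty$. By \eqref{eq:geom}, the terms with $t_{k+1}\le\tau$ add up to a point of $\lambda S_\tau$. If $t_k\ge\tau$, then $\|\xi_k\|_\tau\le G_{t_k}(\xi_k)/\tau$ by \eqref{eq:basic}, so these terms add up to a point of $S_\tau$. At most one term remains, and it belongs to $S_\tau$. Since $\lambda+2\le2\lambda$, we obtain $G(\frac1{2\lambda}\sum\xi_k)\le\tau$. Also $t_m\|\sum\xi_k\|_{t_m}\le\tau$ by \eqref{eq:basic}, and \eqref{eq:resum} follows.

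Let $\Lambda:=2\lambda^2$ and let $c_0\ge1$ be an exponent for which Lemma~\ref{lem:strong} holds. We construct $\psi_k\in\cL_{t_{k+1}}$ recursively. Given $\psi_i$ for $i<k$, set
\[
w_k:=\frac12\Big(w-\frac1\Lambda\sum_{i<k}\psi_i\Big)_+,\qquad A_k:=\{w_k>0\},\qquad R_k:=4t_k|A_k|+2\int_{A_k}\Phi(\nabla w)\,dx.
\]
If $R_k=0$, we stop and let all remaining functions be zero. Otherwise put $\mu_k:=(R_0/R_k)^{1/(2c_0)}$; the estimate \eqref{eq:decrease} from the preceding steps shows that $\mu_k\ge1$. We apply Lemma~\ref{lem:strong} to $w_k$ with the levels $t_k$ and $t_{k+1}$ and the parameter $2\Lambda\mu_k$. We denote the resulting function by $\mu_k\psi_k$ and the resulting number by $s_k$.

The exceptional set $\{\psi_k<2\Lambda w_k\}$ is $A_{k+1}$, and $\Phi(\nabla w_k)\le\frac12\Phi(\nabla w)+\frac12t_k$ by \eqref{eq:geom}. Therefore
\[
s_k\le2t_k|A_k|+\int_{A_k\setminus A_{k+1}}\Phi(\nabla w)\,dx\quad\text{and}\quad t_{k+1}|A_{k+1}|\le\frac{s_k}{2\Lambda}\le\frac{s_k}4.
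\]
These inequalities imply that
\begin{equation}\label{eq:decrease}
s_k\le R_k-R_{k+1}.
\end{equation}
Hence $\sum_ks_k\le R_0\le4E_{T_0}(w)$. It follows that $t_k|A_k|\to0$, so that $R_k\to0$ and $\mu_k\to\infty$, unless the construction stops. Furthermore,
\begin{equation}\label{eq:cost}
\sum_kI_{t_k}(\mu_k\psi_k)\le(2\Lambda)^{c_0}\sum_k\sqrt{\frac{R_0}{R_k}}\,(R_k-R_{k+1})\le2(2\Lambda)^{c_0}R_0\le\lambda^cE_{T_0}(w).
\end{equation}
In particular, $\sum_k\psi_k$ converges absolutely in $W^{1,1}(\Rn)$. We define
\[
\phi_j:=\frac1{2\lambda}\sum_{k:\ T_j\le t_k<T_{j+1}}\psi_k.
\]
By \eqref{eq:geom}, $\phi_j\in\cL_{T_{j+1}}$. Outside the null set $\bigcap_kA_k$ we have $\sum_j\phi_j\ge\lambda w$, and the rest of (a) follows from \eqref{eq:resum} and \eqref{eq:cost}. If $T_1=t_k$, then $\{\phi_0<\lambda w\}=A_k$ and $t_k|A_k|\le R_0/(2\Lambda)$, which gives (c).

Property (b) is clear for Lipschitz functions in $W^{1,1}(\Rn)$, so only $\phi_J$ has to be considered. Choose $m$ such that $t_m\ge T_J$ and $\mu_k\ge2|\mu|$ for $k\ge m$. By \eqref{eq:resum} and \eqref{eq:cost}, the tail $\bar\phi:=\frac1{2\lambda}\sum_{k\ge m}\psi_k$ satisfies $G(2\mu\nabla\bar\phi)\in L^1(\Rn)$. Since $\phi_J-\bar\phi$ is Lipschitz, (b) follows by convexity. This completes the induction.
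\end{proof}

In the rest of this section $u\in W^{1,1}_\loc(\Omega)$ and $\Phi(\nabla u)\in L^1_\loc(\Omega)$. Our first application of the theorem produces the gauge.

\begin{lemma}\label{lem:gauge}
There is a non-negative $\psi\in W^{1,1}(\Rn)$ such that $\Phi(\mu\nabla\psi)\in L^1(\Rn)$ for all $\mu\in\R$ and $u\in L^\infty(D\cap\{\psi\le k\})$ for all $D\Subset\Omega$ and $k>0$.
\end{lemma}

\begin{proof}
Let the open sets $D_j\Subset\Omega$, $j\ge1$, increase to $\Omega$, and let $\eta_j\in C_0^\infty(\Omega)$ satisfy $\chi_{D_j}\le\eta_j\le1$. The quantity $E_1$ of the function $\min\{\eta_j,(\pm u-M)_+\}$, formed with the integrand $\Phi(\pm\,\cdot)$, tends to zero as $M\to\infty$. For a large $M=M_j$ we apply Theorem~\ref{thm:majorant} to these two functions with $J=0$ and $\lambda=4^j$. Let $4^j\psi_j$ be the maximum of the two majorants. Then
\[
\psi_j\ge1\ \text{ a.e.\ in }D_j\cap\{|u|\ge M_j+1\},\qquad\int\psi_j+G_1(4^j\nabla\psi_j)\,dx\le2^{-j},
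\]
and $G(\mu\nabla\psi_j)$ is integrable for all $\mu$. For $\psi:=\sum_j\psi_j$ convexity gives $G(\mu\nabla\psi)\le\sum_j2^{-j}G(2^j\mu\nabla\psi_j)\in L^1(\Rn)$. If $k$ is an integer, then $|u|\le1+\max\{M_i,\dots,M_{i+k}\}$ a.e.\ in $D_i\cap\{\psi\le k\}$.
\end{proof}

We also need to majorize a layer of $u$ of large height $M$. A cut-off function then creates gradients of size $M$, whose energy is out of control. We first discount these gradients and afterwards remove them by a projection. This costs a power of $\log M$, and any bound of order $o(M)$ would suffice later.

\begin{lemma}\label{lem:local}
Let $D\Subset\Omega$ be open and $\lambda>0$. For every large $M$ there is a non-negative $g_M\in W^{1,1}(D)$ such that $g_M\ge\lambda$ a.e.\ in $D\cap\{u\le-2M\}$ and
\[
\int_{D\cap\{g_M>0\}}M+\Phi(-M\nabla g_M)\,dx\le C(\log M)^c,
\]
where $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
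Fix $\eta\in C_0^\infty(\Omega)$ with $\chi_D\le\eta\le1$, and $R\ge1$ with $D\subset B_R$ and $|\nabla\eta|\le R$. Let
\[
H(\xi):=\Phi(-M\xi),\qquad\tilde H(\xi):=\min_{|z|\le R}H(\xi+z),\qquad w:=\min\big\{\eta,(-\tfrac uM-1)_+\big\}.
\]
A tilde marks the objects associated with the convex integrand $\tilde H$. Since $\tilde H(\nabla w)\le\Phi(\nabla u)$ and $M<|u|$ in $\{w>0\}$, the number $\tilde E_M(w)$ is bounded independently of $M$.

In this proof we write $K_\tau:=\{H\le\tau\}$ and $P_\tau:=K_\tau\cap\overline{B_R}$. The volume $|P_\tau|$ is continuous in $\tau$, and $P_\tau=\overline{B_R}$ for large $\tau$. For large $M$ we have $B_{1/M}\subset P_M$. So we can choose $M=T_0<\dots<T_J$ with
\[
|P_{T_{j+1}}|\le2|P_{T_j}|\ \text{ for }j<J,\qquad P_{T_J}=\overline{B_R},\qquad J\le1+n\log_2(RM).
\]
Let $T_{J+1}:=\infty$ and $C_0:=5n/\gamma^2$. We claim that for each $j$ there are an orthogonal projection $\pi$ and a vector $\ell\in\overline{B_R}$ such that
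\begin{equation}\label{eq:proj}
|\xi-\pi\xi|\le C_0R\quad\text{and}\quad H\big(\ell+\tfrac1{C_0}\pi\xi\big)\le\max\{T_j,\tilde G(\xi)\}\quad\text{for all }\xi\in\tilde S_{T_{j+1}}.
\end{equation}
For $j=J$ we take the identity and $\ell=0$, since $H(\xi/2)\le\frac12\tilde H(\xi)+\frac12T_J$.

Let $j<J$, $t:=T_j$ and $T:=T_{j+1}$. By \eqref{eq:John} there is $\ell\in P_t$ with $\ell+\gamma(P_T-P_T)\subset P_t$. For $\tau\ge t$ consider the symmetric convex body $Z_\tau:=\{\zeta:\ell\pm\zeta\in K_\tau\}$. If $\zeta\in Z_T\cap\overline{B_R}$, then $\frac12(\ell\pm\zeta)\in P_T$ and so $\pm\zeta\in P_T-P_T$. Hence $Z_T\cap\overline{B_R}\subset\frac1\gamma Z_t$. Choose a centered ellipsoid $\cE$ with $\cE\subset Z_T\subset n\cE$, and let $\pi$ project onto the span of its semi-axes of length at least $R$. Then
\begin{equation}\label{eq:axes}
\pi\overline{B_R}\cup(\operatorname{id}-\pi)\cE\subset\cE\cap\overline{B_R}\subset\tfrac1\gamma Z_t.
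\end{equation}
Let $\xi\in\tilde S_T$ and $\tau:=\max\{t,\tilde G(\xi)\}\le T$. There are $z_1,z_2\in\overline{B_R}$ with $\xi+z_1,-\xi+z_2\in K_\tau$. We write these two points as $p\pm\xi'$, where $p=\frac12(z_1+z_2)\in P_\tau$ and $z:=\xi-\xi'\in\overline{B_R}$. Their convex combinations with $\ell+\gamma(\ell-p)\in P_t$ include $\ell\pm\frac\gamma{1+\gamma}\xi'$. Thus $\xi'\in\frac2\gamma Z_\tau\subset\frac{2n}\gamma\cE$. Now \eqref{eq:axes} gives $|\xi-\pi\xi|\le C_0R$ and
\[
\pi\xi=\xi'-(\operatorname{id}-\pi)\xi'+\pi z\in C_0Z_\tau,
\]
which proves \eqref{eq:proj}.

We apply Theorem~\ref{thm:majorant} to $\tilde H$ and $w$, with the levels $T_j$ and the parameter $(J+2)C_0(\lambda+4R^2+1)$. This gives $\phi_j\in\tilde\cL_{T_{j+1}}$ with $\sum_j\tilde I_{T_j}(\phi_j)\le C(\log M)^c$ and $\max_j\phi_j\ge C_0(\lambda+4R^2+1)$ a.e.\ in $\{w=1\}$. Fix $j$ and the corresponding $\pi$ and $\ell$. By Fubini's theorem we can choose $y\in B_R\cap\ker\pi$ such that $x\mapsto\phi_j(\pi x+y)$ has the gradient $\pi\nabla\phi_j(\pi x+y)$ a.e.\ and
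\[
\int_{B_R}\big(T_j\phi_j+\tilde G(\nabla\phi_j)\big)(\pi x+y)\,dx\le\tilde I_{T_j}(\phi_j).
\]
For $x\in B_R$ define
\[
v_j(x):=\big(\tfrac1{C_0}\phi_j(\pi x+y)+\ell\cdot x-R^2-1\big)_+.
\]
The first inequality in \eqref{eq:proj} gives $|\phi_j(\pi x+y)-\phi_j(x)|\le2C_0R^2$, so $v_j\ge\frac1{C_0}\phi_j-4R^2-1$. Where $v_j>0$, we have $\phi_j(\pi x+y)\ge1$. Hence the second inequality in \eqref{eq:proj} yields
\[
\int_{B_R\cap\{v_j>0\}}M+H(\nabla v_j)\,dx\le2\tilde I_{T_j}(\phi_j).
\]
Since $w=1$ in $D\cap\{u\le-2M\}$, the function $g_M:=\max_jv_j$ has the required properties.
\end{proof}

\section{Proof of the main result}

We now return to the integrand $F$ and assume \eqref{eq:comp}. Given a function $u$ of finite energy and a stress $\sigma$, we abbreviate the first variation by
\[
\cA(\phi):=\int_\Omega\sigma\cdot\nabla\phi+f\phi\,dx.
\]
We begin with two lemmas that enlarge the class of test functions. Then we construct the stress of a minimizer by duality, and finally we prove the converse and the distributional equation together.

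\subsection*{Enlarging the class of test functions}

Let us call a vector field $p$ \emph{feasible} if $F(\cdot,\nabla u+sp)\in L^1_\loc(\Omega)$ for some $s>0$. In this case $(\sigma\cdot p)_+\in L^1_\loc(\Omega)$. The feasible fields form a convex cone which is stable under multiplication by characteristic functions. It contains $q-\nabla u$ whenever $F(\cdot,q)\in L^1_\loc(\Omega)$.

Test functions supported where $u$ is bounded are a familiar device, see e.g.\ \cite{DegZ96}. Lemma~\ref{lem:local} shows that nothing is lost by using only these.

\begin{lemma}\label{lem:remove}
Suppose that $\cA(\phi)\ge0$ for all non-negative $\phi\in\cV$ such that $\nabla\phi$ is feasible and $u\in L^\infty(\{\phi>0\})$. Then $\cA(\phi)\ge0$ for every non-negative $\phi\in\cV$ such that either $\nabla\phi$ is feasible, or $\phi$ is Lipschitz and $(\sigma\cdot\nabla\phi)_+\in L^1(\Omega)$.
\end{lemma}

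\begin{proof}
In both cases $(\sigma\cdot\nabla\phi)_+$ is integrable and $\nabla\phi-\delta\nabla u$ is feasible for every $\delta>0$. We may assume that $\phi\le1$. Let $D\Subset\Omega$ be a neighborhood of the support of $\phi$, let $\epsilon>0$, and take $g_M$ from Lemma~\ref{lem:local} with $\lambda:=2\beta/\epsilon$. Define
\[
\phi_M:=\big(\phi-\epsilon(\tfrac uM+2)_+-\tfrac\epsilon{2\beta}g_M\big)_+\in\cV.
\]
Almost everywhere in $U_M:=\{\phi_M>0\}$ we have $-2M<u<M/\epsilon$ and
\[
\nabla\phi_M=(\nabla\phi-\delta\nabla u)+\delta(q-\nabla u),\quad\text{where }\delta:=\tfrac\epsilon{2M}\text{ and }q:=-\tfrac M\beta\nabla g_M.
\]
Since $F(x,q)\le\Phi(-M\nabla g_M)+h$, the field $\nabla\phi_M$ is feasible. The assumption and \eqref{eq:stress} give
\[
0\le\cA(\phi_M)\le\int_{U_M}\sigma\cdot\nabla\phi\,dx+\int_\Omega f\phi_M\,dx+\frac\epsilon{2M}\int_D\Phi(-M\nabla g_M)+h\,dx.
\]
By Lemma~\ref{lem:local}, the last term and $|\{g_M>0\}|$ tend to zero as $M\to\infty$. Along a sequence, therefore, $\phi_M\to(\phi-2\epsilon)_+$ and $\chi_{U_M}\nabla\phi\to\chi_{\{\phi>2\epsilon\}}\nabla\phi$ almost everywhere. Fatou's lemma with the majorant $(\sigma\cdot\nabla\phi)_+$ yields $\cA((\phi-2\epsilon)_+)\ge0$. We conclude by letting $\epsilon\to0$.
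\end{proof}

The second lemma gives only an inequality, because $\Phi$ need not be even.

\begin{lemma}\label{lem:mollify}
Let $\zeta\in\cV$ be non-negative with $\zeta\,\sigma\cdot\nabla u\in L^1(\Omega)$ and $\sigma\cdot\nabla\zeta\in L^1(\Omega)$. If $\cA(\zeta\eta)=0$ for all $\eta\in C_0^\infty(\Omega)$, then $\cA(\zeta v)\ge0$ for every bounded function $v$ of finite energy.
\end{lemma}

\begin{proof}
A subscript $\delta$ denotes mollification. By \eqref{eq:stress}, \eqref{eq:comp} and Jensen's inequality,
\[
\zeta\,\sigma\cdot\nabla v_\delta\le\beta\zeta\big(\sigma\cdot\nabla u+F(x,\tfrac1\beta\nabla v_\delta)\big)\le\beta\zeta\big(\sigma\cdot\nabla u+h+\Phi(\nabla v)_\delta\big),
\]
and the right-hand side converges in $L^1(\Omega)$ as $\delta\to0$. We apply Fatou's lemma to this term and dominated convergence to $v_\delta(\sigma\cdot\nabla\zeta+f\zeta)$. This gives $\cA(\zeta v)\ge\limsup_{\delta\to0}\cA(\zeta v_\delta)=0$.
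\end{proof}

\subsection*{Minimizers are solutions}

Let $u$ be a local minimizer. The function $\psi$ from Lemma~\ref{lem:gauge} is a gauge by \eqref{eq:comp}. We call a measurable set \emph{tame} if it is contained in $D\cap\{\psi\le k\}$ for some $D\Subset\Omega$ and $k>0$. Let $Y$ be the space of vector fields $q$ that vanish outside a tame set and satisfy $F(\cdot,\mu q)\in L^1(\Omega)$ for all $\mu\in\R$. Let $X$ be the space of fields $q+b\nabla u$, where $q\in Y$ and $b\in L^\infty(\Omega)$ vanishes outside a tame set. As in convex duality theory \cite{EkeT99}, we consider the convex value function
\[
V(p):=\inf_{\phi\in\cV}\int_\Omega F(x,\nabla u+\nabla\phi+p)-F(x,\nabla u)+f\phi\,dx,\qquad p\in X.
\]
Minimality means that $V(0)=0$.

Let $A$ be tame. The product of a smooth cut-off function and a cut-off function of $\psi$ gives $\zeta\in\cV$ such that $\chi_A\le\zeta\le1$, $\nabla\zeta\in Y$ and $\{\zeta>0\}$ is tame. Choose $M$ with $|u|\le M$ a.e.\ in $\{\zeta>0\}$, and put
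\[
\phi_A:=\big(2M\zeta-M-\max\{u,-M\}\big)_+\in\cV.
\]
Then $u+\phi_A=2M\zeta-M$ in $\{\phi_A>0\}$, so $u+\phi_A$ has finite energy. It equals $M$ in $A$, so its gradient vanishes a.e.\ in $A$. Suppose that $q\in Y$ and $b$ vanish outside $A$. The competitor $\phi_A$ shows that
\begin{equation}\label{eq:Vbound}
V(q)\le C_A+\int_AF(x,q)\,dx
\end{equation}
with a finite constant $C_A$. The competitor $\frac12\phi_A$ shows that $V(q+b\nabla u)<\infty$ when $|b|\le\frac14$, since $F(x,(\frac12+b)\nabla u+q)\le F(x,\nabla u)+F(x,4q)$. Therefore the directional derivative of $V$ at $0$ is a finite sublinear function on $X$. The Hahn--Banach theorem provides a linear functional $L$ on $X$ with $L\le V$. The competitors $0$ and $\mp\phi$ give
\begin{gather}
L(p)\le\int_\Omega F(x,\nabla u+p)-F(x,\nabla u)\,dx\quad\text{for }p\in X,\label{eq:L1}\\
L(\nabla\phi)+\int_\Omega f\phi\,dx=0\quad\text{for }\phi\in\cV\text{ with }\nabla\phi\in X.\label{eq:L2}
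\end{gather}
It remains to show that $L$ is integration against a stress.

We apply \eqref{eq:Vbound} to $\pm\mu\chi_Eq$ and let first $|E|\to0$ and then $\mu\to\infty$. This shows that $L(\chi_Eq)\to0$ as $|E|\to0$, for each $q\in Y$. By \eqref{eq:Vbound}, $L$ is also bounded on $L^\infty(A;\Rn)$. The Radon--Nikodym theorem gives a field $\sigma$, integrable on tame sets, with $L(q)=\int\sigma\cdot q\,dx$ for bounded $q\in Y$. We use \eqref{eq:L1} with $p=\chi_E\xi$, where $\xi\in\mathbb Q^n$ and $\nabla u$ is bounded on the tame set $E$, and find that $\sigma$ is a stress. Next we use \eqref{eq:Vbound} with $q=\chi_{A\cap\{|\nabla u|\le j\}}\nabla u$ and let $j\to\infty$. This gives $\sigma\cdot\nabla u\in L^1(A)$. By \eqref{eq:stress} and truncation, $L(q)=\int\sigma\cdot q\,dx$ for all $q\in Y$.

For bounded $b$ vanishing outside a tame set, we consider the defect
\[
N(b):=L(b\nabla u)-\int_\Omega b\,\sigma\cdot\nabla u\,dx.
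\]
It does not change when $b$ is replaced by $b_j:=\chi_{\{|\nabla u|>j\}}b$. If $0\le b\le1$, then $L(-b_j\nabla u)\le0$ by \eqref{eq:L1}, and so $N(b)\ge-\int b_j\,\sigma\cdot\nabla u\,dx\to0$. Thus $N$ is a positive functional. By \eqref{eq:L2}, the function $\zeta$ above satisfies the assumptions of Lemma~\ref{lem:mollify}. Taking for $v$ the truncation of $u$ at $\pm M$, we obtain $\cA(\zeta u)\ge0$. But \eqref{eq:L2} with $\phi=\zeta u$ reads $\cA(\zeta u)+N(\zeta)=0$. Hence $N(\zeta)=0$. Since $A$ was arbitrary, positivity implies that $N=0$.

We have shown that $L(p)=\int\sigma\cdot p\,dx$ for all $p\in X$. The gradient of $\eta\,\theta(u,\psi)$ belongs to $X$, so \eqref{eq:L2} says that $u$ is a renormalized solution.

\subsection*{Solutions are minimizers}

Let $u$ be a renormalized solution with stress $\sigma$ and gauge $\psi$. We verify the assumption of Lemma~\ref{lem:remove}. After multiplying $\phi\ge0$ by a positive constant, we may assume that $u+\phi$ has finite energy. Choose $M$ with $|u|+\phi\le M$ a.e.\ in $\{\phi>0\}$, and define
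\[
\phi_k:=\min\big\{\phi,\,(M-(\psi-k)_+-u)_+\big\}.
\]
Then $\phi_k=\phi$ in $\{\psi\le k\}$ and $\phi_k=0$ in $\{\psi\ge k+2M\}$. The gradient of $u+\phi_k$ equals $\nabla u$, $\nabla u+\nabla\phi$ or $-\nabla\psi$ almost everywhere. So $u+\phi_k$ has finite energy, and
\begin{equation}\label{eq:major}
\sigma\cdot\nabla\phi_k\le F(x,\nabla u+\nabla\phi)+F(x,-\nabla\psi).
\end{equation}
Choose a non-negative $\zeta=\eta\,\theta(u,\psi)$ as in Definition~\ref{def} with $\zeta=1$ in $\{\phi_k>0\}$. Let $\Theta\in C^1(\R)$ be bounded, with $0\le\Theta'\le1$ and $\Theta(s)=s$ for $|s|\le M$. Then
\[
\phi_k=\zeta\,\Theta(u+\phi_k)-\zeta\,\Theta(u).
\]
We have $\cA(\zeta\,\Theta(u+\phi_k))\ge0$ by Lemma~\ref{lem:mollify} and $\cA(\zeta\,\Theta(u))=0$ by Definition~\ref{def}. Hence $\cA(\phi_k)\ge0$. By \eqref{eq:major} and Fatou's lemma, $\cA(\phi)\ge0$.

Thus the conclusion of Lemma~\ref{lem:remove} holds. It also holds for non-positive $\phi$, as we see by replacing $u$, $\sigma$, $f$ and $F(x,\xi)$ with $-u$, $-\sigma$, $-f$ and $F(x,-\xi)$. Both alternatives in the lemma pass from $\phi$ to $\max\{\phi,0\}$ and $\min\{\phi,0\}$. Therefore the conclusion holds without any restriction on the sign of $\phi$.

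Now let $\phi\in\cV$. If $u+\phi$ does not have finite energy, then \eqref{eq:min} is trivial. Otherwise $\nabla\phi$ is feasible, and the left-hand side of \eqref{eq:min} is at least $\cA(\phi)\ge0$. So $u$ is a local minimizer.

\subsection*{The distributional equation}

Let $\phi\in\cV$ be Lipschitz and suppose that the integral $\cA(\phi)$ exists. Changing the sign of $\phi$ if necessary, we may assume that $(\sigma\cdot\nabla\phi)_+$ is integrable. We have just seen that then $\cA(\phi)\ge0$. In particular, the negative part of $\sigma\cdot\nabla\phi$ is integrable as well. The same argument now applies to $-\phi$ and gives $\cA(\phi)=0$. Theorem~\ref{thm:main} is proved.

\begin{proof}[Proof of Corollary~\ref{cor}]
(1) Let $\phi\in\cV$ be non-negative with feasible gradient. As $s\searrow0$, the quotients $\frac1s(F(x,\nabla u+s\nabla\phi)-F(x,\nabla u))$ are eventually integrable and decrease to $F'(x,\nabla u)\cdot\nabla\phi$. Monotone convergence gives $\cA(\phi)\ge0$, so Lemma~\ref{lem:remove} applies. It yields the claim unless $\cA(\eta)=+\infty$, in which case there is nothing to prove.

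(2) Let $\psi$ be given by Lemma~\ref{lem:gauge} for the whole of $\Omega$. The proof above shows that $u$ is a renormalized solution in each of the neighborhoods, with this gauge and the unique stress $F'(\cdot,\nabla u)$. By a partition of unity applied to $\eta$, it is a renormalized solution in $\Omega$. Hence it is a local minimizer by Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}
If the minimizer is locally bounded, then $\psi=0$ has the properties in Lemma~\ref{lem:gauge}. In this case $\sigma$ and $\sigma\cdot\nabla u$ are locally integrable, and the equation holds in the sense of distributions in all of $\Omega$.
\end{remark}

\begin{remark}
The necessary conditions extend to energies $F(x,\nabla u)+g(x,u)$ as in \cite{CelM09}. Suppose that $g(x,\cdot)\in C^1(\R)$ and $\sup_{|s|\le1}|g_u(\cdot,u+s)|\in L^1_\loc(\Omega)$. We compare the minimizer $u$ with $u+s\phi$, divide by $s$, use the convexity of $F$ and let $s\searrow0$. This gives \eqref{eq:min} with $f=g_u(\cdot,u)$, so Theorem~\ref{thm:main} applies.
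\end{remark}

\end{document}
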